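\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Rig}{\mathcal{R}}

\begin{document}

\title{Explicit rigid matrices beyond the logarithmic bottleneck}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A matrix is rigid if many of its entries must be changed in order to lower its rank.
Random matrices are very rigid, but for $N\times N$ matrices that can be built in polynomial time, the best bound since the 1990s has been that $\Omega(\frac{N^2}{r}\log\frac{N}{r})$ changes are needed to reach rank $r$.
We improve this to $\Omega(\frac{N^2}{r}\log^2\frac{N}{r})$ over every fixed finite field, for all ranks between $\log^2N$ and a small constant multiple of $N$.
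The proof resembles arguments in the study of deterministic restricted isometries: we pass to a frame of low coherence and estimate flat sums of its vectors.
The improved bound holds for Paley graphs of prime order $p$ over $\F_2$ at all ranks from $\log^2p$ to $p^{1/3}$, and we determine their rigidity asymptotically at ranks $o(\log^2p)$.
The argument extends to nonlinear and adaptive computation.
This gives new lower bounds for succinct data structures, as well as an explicit linear map that requires $\Omega(N\log^2N)$ wires in depth-two circuits with arbitrary gates.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an $N\times N$ matrix over a field $\F$, and suppose we wish to multiply many vectors by $A$.
This is cheap if $A$ has low rank, and it is also cheap if $A$ is sparse.
It therefore remains cheap whenever
\begin{equation}
\label{eq.decomposition}
A=L+E,
\end{equation}
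with $L$ of low rank and $E$ sparse.
Valiant~\cite{Valiant} proposed ruling out such decompositions as a way of proving that a linear map is hard to compute.

\begin{defn}
The \emph{rigidity} $\Rig_A^\F(r)$ of a matrix $A$ is the smallest number of nonzero entries of $E$, over all decompositions \eqref{eq.decomposition} over $\F$ in which $L$ has rank at most $r$.
\end{defn}

Valiant showed that rigidity $N^{1+\varepsilon}$ at rank $\varepsilon N$ excludes linear circuits of linear size and logarithmic depth.
Razborov~\cite{Razborov} showed that rigidity $\Omega(N^2)$ over a finite field, at a rank that is more than quasipolynomial in $\log N$, gives lower bounds for the polynomial hierarchy in communication complexity.
A random matrix meets both requirements.
The difficulty is to find \emph{explicit} matrices, meaning matrices that a deterministic algorithm can write down in time polynomial in $N$.
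The benchmark is the following:

\begin{thm}[see \cite{Friedman,SSS}]
\label{thm.classical}
For every finite field $\F$ there is a constant $c>0$ such that, for $\log^2N\leq r\leq cN$, some explicit $N\times N$ matrix $A$ satisfies
\begin{equation*}
\Rig_A^\F(r)\geq c\,\frac{N^2}{r}\log\frac{N}{r}.
\end{equation*}
\end{thm}

Improving on Theorem~\ref{thm.classical} by more than a constant factor is a long-standing problem~\cite{DGW,Lokam}, and we call this bound the \emph{logarithmic bottleneck}.
Stronger bounds are known if one relaxes explicitness, say by allowing $\mathrm{O}(N)$ random bits~\cite{GoldreichTal} or an NP oracle~\cite{AlmanChen,BHPT}.
For explicit matrices, Alman and Liang~\cite{AlmanLiang} obtained the sharp bound $(\frac12-o(1))N^2$ at ranks up to $c\log N$.
Lovett~\cite{Lovett} observed that a conjecture on sparse real matrices of low rank would supply a second logarithm over $\mathbb{R}$.
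To our knowledge, no unconditional construction in polynomial time has passed the bottleneck.

In this paper, we pass it over every fixed finite field.
Theorem~\ref{thm.main} gives explicit matrices with
\begin{equation}
\label{eq.main}
\Rig_A^\F(r)\geq cN^2\min\Big\{1,\frac{1}{r}\log^2\frac{N}{r}\Big\}
\qquad\mbox{for }1\leq r\leq cN.
\end{equation}
In particular, the rank at which an explicit matrix is known to have rigidity $\Omega(N^2)$ rises from $\log N$ to $\log^2N$.
This is still far from the requirements of Valiant and Razborov, which remain open, and our proof does not apply to infinite fields.

Our argument has parallels in the work of Bandeira, Fickus, Mixon and Wong~\cite{BFMW} on deterministic restricted isometries.
Building on Bourgain et al.~\cite{BDFKK}, they control a frame through its \emph{flat} sums, that is, unweighted sums of its vectors.
They also take high powers to expose cancellation, and they apply both ideas to the Legendre symbols in the Gram matrix of the Paley frame.
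We use similar tools for a different purpose, although we need none of their theorems.
We show that a decomposition \eqref{eq.decomposition}, once raised to a suitable power, produces long flat sums in a frame whose coherence is too small to allow them.

Section~2 reviews the two classical proofs of Theorem~\ref{thm.classical}, each of which gains its logarithm for a different reason.
Section~3 uses flat sums to collect both logarithms at once.
Section~4 shows that the linearity of \eqref{eq.decomposition} is not needed: by Theorem~\ref{thm.data structure}, the same bound holds for data structures with arbitrary preprocessing and adaptive queries.
In Section~5, we apply these criteria to small-bias sets and to Paley graphs.
There we also prove that multiplying by the Paley matrix of order $p$ takes $\Omega(p\log^2p)$ wires in depth two, and we show that our criteria are sharp up to a constant factor.
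Logarithms are natural throughout.

\section{Classical techniques}

This section is an informal review, and nothing in it is used in later proofs.
Take a $k\times n$ matrix $G=L+E$ over a fixed finite field $\F$.
Suppose $L$ has rank $r$, and that at most a fraction $\delta$ of the entries in each row and column of $E$ are nonzero.

\subsection{Short dependencies}

If $\binom{k}{s}>|\F|^r$, then two different sets of $s$ rows of $L$ have the same sum.
This gives a nonzero row vector $w$ with at most $2s$ nonzero entries such that $wL=0$, and we can take $s$ on the order of $r/\log\frac{k}{r}$.
Then $wG=wE$ has at most $2s\delta n$ nonzero entries.
If $G$ generates a code of constant relative distance, it follows that $\delta$ is at least on the order of $\frac{1}{r}\log\frac{k}{r}$.
This is Friedman's argument~\cite{Friedman}.
Its logarithm comes from the fact that the dependency involves far fewer than $r$ rows.

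\subsection{Untouched submatrices}

Now pick $r+1$ rows at random.
We expect $E$ to vanish on these rows in about $(1-\delta)^{r+1}n$ columns or more, and on the resulting submatrix, $G$ has rank at most $r$.
If every $(r+1)\times(r+1)$ submatrix of $G$ is invertible, then there are at most $r$ such columns, and so $\delta$ is at least on the order of $\frac{1}{r}\log\frac{n}{r}$.
This is the argument of Shokrollahi, Spielman and Stemann~\cite{SSS}, who also give a version for small fields.
Its logarithm comes from the fact that a polynomially small fraction of untouched columns is enough for a contradiction.

It is tempting to run the second argument on the short dependencies from the first.
There are two obstacles.
Short dependencies are rare, so the rows they involve need not behave like random rows.
Also, over a small field, $wG$ vanishes on a constant fraction of the columns by chance, and these can hide the few untouched ones.
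The next section removes both obstacles by working with a sum of squares.

\section{Rigidity from flat sums}

For the rest of the paper, $\ell$ is a prime and $\omega:=e^{2\pi\mathrm{i}/\ell}$.
A vector is \emph{$s$-sparse} if it has at most $s$ nonzero entries.
We first observe that prime fields suffice:

\begin{lem}
\label{lem.descent}
If $G$ has entries in $\F_\ell$ and $|\F|=\ell^d$, then $\Rig_G^\F(r)\geq\Rig_G^{\F_\ell}(dr)$.
\end{lem}

\begin{proof}
Pick an $\F_\ell$-linear map $\tau\colon\F\to\F_\ell$ that fixes $\F_\ell$.
A matrix of rank at most $r$ over $\F$ has the form $L[x,y]=a_x\cdot b_y$ with $a_x,b_y\in\F^r$.
Since $\tau(a\cdot b)$ is an $\F_\ell$-bilinear form on a space of dimension $dr$, applying $\tau$ to each entry of $L$ gives a matrix of rank at most $dr$ over $\F_\ell$.
This matrix agrees with $G$ wherever $L$ does.
\end{proof}

Our matrices will satisfy the following form of the small-bias condition of Naor and Naor~\cite{NaorNaor}:

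\begin{defn}
A $k\times n$ matrix $G$ over $\F_\ell$ is \emph{$(s,\beta)$-balanced} if
\begin{equation*}
\bigg|\frac{1}{n}\sum_{y=1}^n\omega^{(wG)[y]}\bigg|\leq\beta
\end{equation*}
for every nonzero $s$-sparse row vector $w\in\F_\ell^k$.
It is \emph{$\beta$-balanced} if this holds for every nonzero $w$.
\end{defn}

This is a statement about coherence.
To each $w\in\F_\ell^k$, associate the unit vector $\varphi_w\in\mathbb{C}^n$ with entries
\begin{equation*}
\varphi_w[y]:=n^{-1/2}\omega^{(wG)[y]}.
\end{equation*}
If $G$ is $(s,\beta)$-balanced, then $|\langle\varphi_w,\varphi_{w'}\rangle|\leq\beta$ whenever $w-w'$ is nonzero and $s$-sparse.
For a set $\mathcal{I}$ whose differences are all $s$-sparse, expanding the square then gives
\begin{equation}
\label{eq.flat}
\bigg\|\frac{1}{|\mathcal{I}|}\sum_{w\in\mathcal{I}}\varphi_w\bigg\|^2\leq\beta+\frac{1}{|\mathcal{I}|}.
\end{equation}
This is the Gershgorin estimate of~\cite{BFMW} applied to a flat vector, and it is also the computation behind the Johnson bound in coding theory.
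We need an averaged version, in which $\mathcal{I}$ is replaced by the conditional distribution of a random vector $W$ given some partial information $V$.
All of our random variables take finitely many values, and we write
\begin{equation*}
\pi(W|V):=\sum_v\max_w\Pr[W=w,\,V=v]
\end{equation*}
for the best probability of guessing $W$ from $V$.

\begin{lem}
\label{lem.flat}
Let $G$ be a $k\times n$ matrix which is $(m,\beta)$-balanced.
Let $W\in\F_\ell^k$ and $V$ be random variables such that any two values of $W$ that can occur with the same value of $V$ have an $m$-sparse difference.
Then for any complex-valued functions $g_1,\ldots,g_n$ of modulus at most $1$,
\begin{equation*}
\frac{1}{n}\sum_{y=1}^n\Big|\E\Big[\omega^{(WG)[y]}\,\overline{g_y(V)}\Big]\Big|^2\leq\beta+\pi(W|V).
\end{equation*}
\end{lem}

\begin{proof}
Put $\psi_V:=\E[\varphi_W|V]$.
Conditioning on $V$ and applying the Cauchy--Schwarz inequality gives
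\begin{equation*}
\Big|\E\Big[\omega^{(WG)[y]}\,\overline{g_y(V)}\Big]\Big|^2
=n\Big|\E\Big[\psi_V[y]\,\overline{g_y(V)}\Big]\Big|^2
\leq n\,\E\big|\psi_V[y]\big|^2,
\end{equation*}
and so it suffices to bound $\E\|\psi_V\|^2$.
Let $W'$ be a conditionally independent copy of $W$ given $V$.
Since $W-W'$ is $m$-sparse, we have
\begin{equation*}
\E\|\psi_V\|^2=\E\langle\varphi_W,\varphi_{W'}\rangle\leq\beta+\Pr[W=W'].
\end{equation*}
Finally,
\begin{equation*}
\Pr[W=W']=\sum_v\sum_w\frac{\Pr[W=w,\,V=v]^2}{\Pr[V=v]}\leq\pi(W|V).
\qedhere
\end{equation*}
\end{proof}

To keep $\pi(W|V)$ small, we use the fact that a random sparse vector is hard to guess.
Write $\mathbf{e}_x$ for the $x$th standard basis vector.
The following routine estimate is proved in the Appendix.

\begin{lem}
\label{lem.noise}
Let $x_1,\ldots,x_j$ be independent and uniform in $\{1,\ldots,h\}$, where $1\leq j\leq h/8$.
Then for every $z\in\F_\ell^h$,
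\begin{equation*}
\Pr[\mathbf{e}_{x_1}+\cdots+\mathbf{e}_{x_j}=z]\leq(8j/h)^{j/2}.
\end{equation*}
\end{lem}

We can now state our first criterion for rigidity.

\begin{thm}
\label{thm.flat to rigid}
Let $G$ be a $k\times n$ matrix which is $(2s,\beta)$-balanced, where $s$ is an integer with $1\leq s\leq k/8$.
Then
\begin{equation*}
\Rig_G^{\F_\ell}(r)\geq\Big(1-\frac{1}{\ell}\Big)\Big(1-\gamma^{1/(2s)}\Big)kn,
\qquad
\gamma:=\beta+\ell^r\Big(\frac{8s}{k}\Big)^{s/2}.
\end{equation*}
\end{thm}

\begin{proof}
Take $G=L+E$, where $L$ has rank at most $r$, and define
\begin{equation*}
\rho_y:=\frac{1}{k}\sum_{x=1}^k\omega^{E[x,y]}.
\end{equation*}
Draw $x_1,\ldots,x_s$ independently and uniformly from $\{1,\ldots,k\}$, and put $W:=\mathbf{e}_{x_1}+\cdots+\mathbf{e}_{x_s}$ and $V:=WL$.
Any two values of $W$ have a $2s$-sparse difference.
Also, $V$ takes at most $\ell^r$ values, and so Lemma~\ref{lem.noise} gives $\pi(W|V)\leq\ell^r(8s/k)^{s/2}$.
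With $g_y(V):=\omega^{V[y]}$, independence gives
\begin{equation*}
\E\Big[\omega^{(WG)[y]}\,\overline{g_y(V)}\Big]
=\E\Big[\omega^{(WE)[y]}\Big]
=\E\prod_{i=1}^s\omega^{E[x_i,y]}
=\rho_y^s.
\end{equation*}
By Jensen's inequality and Lemma~\ref{lem.flat}, we therefore have
\begin{equation}
\label{eq.power}
\bigg|\frac{1}{kn}\sum_{x,y}\omega^{E[x,y]}\bigg|^{2s}
\leq\frac{1}{n}\sum_{y=1}^n|\rho_y|^{2s}
\leq\gamma.
\end{equation}
For every nonzero $\lambda\in\F_\ell$, the matrix $\lambda G$ is also $(2s,\beta)$-balanced, and so \eqref{eq.power} holds with $\lambda E$ in place of $E$.
Thus, the fraction of entries of $E$ that vanish is
\begin{equation*}
\frac{1}{\ell}\sum_{\lambda\in\F_\ell}\frac{1}{kn}\sum_{x,y}\omega^{\lambda E[x,y]}
\leq\frac{1}{\ell}+\Big(1-\frac{1}{\ell}\Big)\gamma^{1/(2s)}.
\qedhere
\end{equation*}
\end{proof}

Both logarithms of Section~2 are visible here.
The second term of $\gamma$ becomes small once $s$ is a large multiple of $r/\log\frac{k}{r}$, as in the first argument.
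When the first term dominates, $1-\gamma^{1/(2s)}$ is on the order of $\min\{1,\frac{1}{s}\log\frac{1}{\beta}\}$, as in the second.

Several earlier ideas are close to this proof.
Arvind and Srinivasan~\cite{ArvindSrinivasan} and Alon and Cohen~\cite{AlonCohen} showed that small-bias sets contain points far from any given subspace of moderate dimension, with the classical parameters.
Adding independent samples to gain entropy, at the price of a power of the bias, is standard in the study of two-source extractors; see~\cite{Lewko}.
The same exchange leads Brakerski et al.~\cite{BLVW} to the noise rate $\frac{1}{r}\log^2r$ in their work on decoding balanced codes of dimension $r$.
What matters for rigidity is that conditioning on $V$ lets us make this exchange with no assumption on $L$ other than its rank.

\section{Data structures and random corruption}

A decomposition $G=L+E$ gives a way to store a vector $w$ so that entries of $wG$ are quick to retrieve.
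We keep $w$ together with $r$ extra symbols that determine $wL$, and then each entry of $wG$ requires few entries of $w$.
In this section, we allow any storage scheme of the same size.

\begin{defn}
Let $G$ be a $k\times n$ matrix over $\F_\ell$.
A \emph{data structure for $G$ with redundancy $r$} consists of an integer $h$ with $k\leq h\leq k+r$, along with
\begin{itemize}
\item[(i)] an arbitrary map $u\colon\F_\ell^k\to\F_\ell^h$, called the \emph{memory},
\item[(ii)] an arbitrary map $a\colon\F_\ell^k\to\F_\ell^{k+r-h}$, called the \emph{advice}, and
\item[(iii)] for each $y$, a deterministic algorithm that is given $a(w)$, adaptively reads entries of $u(w)$, and returns $(wG)[y]$.
\end{itemize}
It is \emph{systematic} if $h=k$ and $u(w)=w$.
Its \emph{query time} is the number of distinct entries read, averaged over all $y$ and $w$.
\end{defn}

We regard each algorithm as a decision tree for each value of the advice, so that it returns an element of $\F_\ell$ on every memory, valid or not.
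For good binary codes, G\'{a}l and Miltersen~\cite{GalMiltersen} proved that the query time $t$ satisfies $t(r+1)=\Omega(k)$.
The cell sampling method (see~\cite{Larsen}) erases a random part of the memory, and like the argument with untouched submatrices, it can gain one logarithm.
We gain two:

\begin{thm}
\label{thm.data structure}
Put $C:=512\log\ell$, and suppose $r\geq1$, $k\geq C^2r$ and $0<\beta\leq\frac{1}{9}$.
Take a data structure with redundancy $r$ for a $k\times n$ matrix $G$.
Assume either that $G$ is $\beta$-balanced, or that $G$ is $(Cr,\beta)$-balanced and the data structure is systematic.
Then the query time satisfies
\begin{equation*}
t\geq\frac{k}{C}\min\Big\{1,\frac{1}{r}\log\frac{k}{r}\log\frac{1}{\beta}\Big\}.
\end{equation*}
\end{thm}

The idea is to corrupt entries of the memory instead of erasing them.
An erasure destroys one symbol of information, whereas each of $s$ errors in unknown locations destroys on the order of $\log\frac{k}{s}$ symbols.
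The drawback is that an algorithm cannot tell whether it has read a corrupted entry, and its wrong answers might cancel its right ones.
We prevent this by revealing a random half of the locations, which lets us give every affected answer a random sign.

\begin{lem}
\label{lem.corruption}
Take a data structure for $G$ with redundancy $r$ and query time $t$, and an integer $s$ with $1\leq s\leq k/8$.
Assume either that $G$ is $\beta$-balanced, or that $G$ is $(2s,\beta)$-balanced and the data structure is systematic.
Then
\begin{equation*}
\Big(1-\frac{t}{h}\Big)^{2s}\leq\beta+e^{-s/8}+\ell^r\Big(\frac{8s}{k}\Big)^{s/8}.
\end{equation*}
\end{lem}

\begin{proof}
Draw $W\in\F_\ell^k$, locations $x_1,\ldots,x_s\in\{1,\ldots,h\}$ and a subset $\mathcal{J}\subseteq\{1,\ldots,s\}$, all uniformly and independently.
Define
\begin{equation*}
\tilde{u}:=u(W)+\sum_{i=1}^s\mathbf{e}_{x_i},
\qquad
V:=\big(a(W),\,\tilde{u},\,\mathcal{J},\,(x_i)_{i\in\mathcal{J}}\big).
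\end{equation*}
In the systematic case, every value of $W$ that is consistent with $V$ differs from $\tilde{u}$ in at most $s$ entries.
Hence Lemma~\ref{lem.flat} applies under either assumption, with $m=k$ or $m=2s$.

We first bound $\pi(W|V)$.
Condition on $\mathcal{J}$ and $(x_i)_{i\in\mathcal{J}}$, and let $j:=s-|\mathcal{J}|$ be the number of hidden locations.
Suppose $j\geq s/4$.
The pair $(a(W),\tilde{u})$ takes at most $\ell^{k+r}$ values.
By Lemma~\ref{lem.noise}, each of them occurs together with any given value of $W$ with conditional probability at most
\begin{equation*}
\ell^{-k}(8j/h)^{j/2}\leq\ell^{-k}(8s/k)^{s/8}.
\end{equation*}
The conditional probability of guessing $W$ is therefore at most $\ell^r(8s/k)^{s/8}$.
Since Hoeffding's inequality gives $\Pr[j<s/4]\leq e^{-s/8}$, we conclude that
\begin{equation}
\label{eq.guess}
\pi(W|V)\leq e^{-s/8}+\ell^r(8s/k)^{s/8}.
\end{equation}

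Next, we choose the functions $g_y$.
Run the $y$th algorithm with advice $a(W)$ on the corrupted memory $\tilde{u}$.
Let $\tilde{\mathcal{T}}_y$ be the set of locations it reads, and let $\tilde{o}_y$ be its output.
Both are determined by $V$, and so we may define
\begin{equation*}
g_y(V):=\omega^{\tilde{o}_y}(-1)^{|\{i\in\mathcal{J}\,:\,x_i\in\tilde{\mathcal{T}}_y\}|}.
\end{equation*}
Fix $W$ and $x_1,\ldots,x_s$, which fixes $\tilde{\mathcal{T}}_y$ and $\tilde{o}_y$.
The average of the above sign over $\mathcal{J}$ is $1$ if no $x_i$ lies in $\tilde{\mathcal{T}}_y$, and it is $0$ otherwise.

Now let $\mathcal{T}_y$ be the set of locations read on the true memory $u(W)$, with the same advice.
The two runs are identical until one of the locations $x_i$ is read.
Hence no $x_i$ lies in $\tilde{\mathcal{T}}_y$ precisely when no $x_i$ lies in $\mathcal{T}_y$, and in this event $\tilde{o}_y=(WG)[y]$.
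Since $\mathcal{T}_y$ depends only on $W$, it follows that
\begin{equation*}
\E\Big[\omega^{(WG)[y]}\,\overline{g_y(V)}\Big]
=\Pr\big[x_1,\ldots,x_s\notin\mathcal{T}_y\big]
=\E\Big(1-\frac{|\mathcal{T}_y|}{h}\Big)^s.
\end{equation*}
By Jensen's inequality, the average over $y$ of the square of this quantity is at least $(1-t/h)^{2s}$.
Lemma~\ref{lem.flat} and \eqref{eq.guess} now complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.data structure}]
Put $R:=k/r$.
Since $R\geq C^2$ and $C>354$, we have $\log R\geq4$.
Take
\begin{equation*}
s:=\bigg\lceil\frac{C}{16}\max\Big\{1,\frac{r}{\log R}\Big\}\bigg\rceil,
\end{equation*}
so that
\begin{equation}
\label{eq.choice of s}
22\leq s\leq\frac{C}{8}\max\Big\{1,\frac{r}{\log R}\Big\}\leq\frac{Cr}{8}.
\end{equation}
In particular, $2s\leq Cr$ and $8s/k\leq C/R\leq R^{-1/2}$, and so Lemma~\ref{lem.corruption} applies.
Our choice of $s$ also gives $r\log\ell=Cr/512\leq\frac{s}{32}\log R$, whence
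\begin{equation*}
\ell^r(8s/k)^{s/8}\leq R^{s/32}R^{-s/16}\leq e^{-s/8}.
\end{equation*}
Since $\eta:=\max\{\beta,e^{-s/8}\}$ is at most $\frac19$, the lemma gives $(1-t/h)^{2s}\leq3\eta\leq\eta^{1/2}$.
That is,
\begin{equation*}
1-\frac{t}{h}\leq e^{-\theta},
\qquad
\theta:=\min\Big\{\frac{\log(1/\beta)}{4s},\frac{1}{32}\Big\}.
\end{equation*}
Using $h\geq k$ and $1-e^{-\theta}\geq\theta/2$, followed by \eqref{eq.choice of s}, we get
\begin{equation*}
\frac{t}{k}
\geq\min\Big\{\frac{\log(1/\beta)}{8s},\frac{1}{64}\Big\}
\geq\min\Big\{\frac{\log(1/\beta)\log R}{Cr},\frac{\log(1/\beta)}{C},\frac{1}{64}\Big\}.
\end{equation*}
The last two terms in this minimum are both at least $1/C$.
\end{proof}

Specializing to linear data structures gives a convenient form of our rigidity criterion:

\begin{cor}
\label{cor.rigid}
Take $C$, $r$, $k$ and $\beta$ as in Theorem~\ref{thm.data structure}.
Then every $k\times n$ matrix $G$ which is $(Cr,\beta)$-balanced satisfies
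\begin{equation*}
\Rig_G^{\F_\ell}(r)\geq\frac{kn}{C}\min\Big\{1,\frac{1}{r}\log\frac{k}{r}\log\frac{1}{\beta}\Big\}.
\end{equation*}
\end{cor}

\begin{proof}
Suppose $G=XY+E$, where $X$ has $r$ columns.
Take $u(w):=w$ and $a(w):=wX$, and compute $(wG)[y]$ by reading $w$ on the support of the $y$th column of $E$.
This data structure is systematic, and if its query time is $t$, then $E$ has $nt$ nonzero entries.
\end{proof}

\section{Explicit matrices and their consequences}

It remains to supply balanced matrices.
In this section, $\F$ is a fixed field of order $q=\ell^d$, the constant $C$ is the one from Theorem~\ref{thm.data structure}, and $c$ denotes a sufficiently small positive constant that depends only on $q$.

\subsection{Small-bias sets}

A matrix is $\beta$-balanced precisely when its columns form a $\beta$-biased multiset in $\F_\ell^k$.
We need a construction whose size is linear in $k$:

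\begin{thm}[see \cite{ABNNR,NaorNaor} for $\ell=2$, and \cite{JalanMoshkovitz} in general]
\label{thm.small bias}
For every prime $\ell$, there is an integer $D\geq1$ and a deterministic algorithm with the following property.
Given $k$ and an integer $1/\beta\geq2$, it outputs a $\beta$-balanced $k\times n$ matrix over $\F_\ell$ with $n\leq k\beta^{-D}$, in time polynomial in $k/\beta$.
\end{thm}

Tiling a square with copies of such a matrix proves our main result.

\begin{thm}
\label{thm.main}
There is a deterministic algorithm that, given $N$ and $1\leq r\leq cN$, runs in time polynomial in $N$ and outputs an $N\times N$ matrix $A$ over $\F_\ell$ with
\begin{equation*}
\Rig_A^\F(r)\geq cN^2\min\Big\{1,\frac{1}{r}\log^2\frac{N}{r}\Big\}.
\end{equation*}
\end{thm}

\begin{proof}
Put $R:=N/r$, which is as large as we like if $c$ is small.
Take $k:=\lfloor rR^{1/2}\rfloor$ and $1/\beta:=\lfloor R^{1/(2D)}\rfloor$, and let $G$ be the $k\times n$ matrix from Theorem~\ref{thm.small bias}.
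Then $k\leq N$ and $n\leq kR^{1/2}\leq N$.
For large $R$, we also have
\begin{equation*}
\frac{k}{dr}\geq R^{1/4}\geq C^2,
\qquad
\beta\leq R^{-1/(4D)}\leq\frac19.
\end{equation*}
Lemma~\ref{lem.descent} and Corollary~\ref{cor.rigid} then give
\begin{equation*}
\Rig_G^\F(r)\geq\frac{kn}{C}\min\Big\{1,\frac{\log^2R}{16Ddr}\Big\}.
\end{equation*}
Build $A$ from a $\lfloor N/k\rfloor\times\lfloor N/n\rfloor$ array of copies of $G$, padded with zeros.
There are at least $N^2/(4kn)$ copies.
Every submatrix of a matrix of rank at most $r$ has rank at most $r$, and so each copy requires at least $\Rig_G^\F(r)$ changes.
\end{proof}

Similarly, taking $\beta=1/k$ in Theorems~\ref{thm.data structure} and~\ref{thm.small bias} gives the following:

\begin{cor}
There is an explicit matrix over $\F_\ell$ with $k$ rows and polynomially many columns for which every data structure with redundancy $1\leq r\leq k/C^2$ has query time at least
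$\frac{k}{C}\min\{1,\frac{1}{r}\log\frac{k}{r}\log k\}$.
\end{cor}

For example, $tr=\Omega(k\log^2k)$ whenever $\log^2k\leq r\leq k^{0.99}$.
Dvir, Golovnev and Weinstein~\cite{DGW} had shown that better lower bounds for succinct linear data structures would entail progress on rigidity, and here the two advance together.

\subsection{Paley matrices}

The matrix in Theorem~\ref{thm.main} depends on $r$.
We now give a single classical matrix that works for a wide range of ranks.
Pick a prime $p\equiv1\bmod\ell$ and a multiplicative character $\chi$ of $\F_p$ of order $\ell$.
Define the $p\times p$ \emph{Paley matrix} $P$ over $\F_\ell$ by
\begin{equation*}
\omega^{P[x,y]}=\chi(x-y)\quad\mbox{for }x\neq y,
\qquad
P[x,x]=0.
\end{equation*}
When $\ell=2$ and $p\equiv1\bmod4$, this is the adjacency matrix of the graph that~\cite{BFMW} associates with the Paley equiangular tight frame.
That graph is isomorphic to the Paley graph.
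The following consequence of Weil's bound is well known; compare~\cite{AGHP}.

\begin{lem}
\label{lem.weil}
The Paley matrix is $(s,s/\sqrt{p})$-balanced for every $s\geq1$.
\end{lem}

\begin{proof}
We may assume $s\leq\sqrt{p}$.
Suppose $w$ has $j$ nonzero entries, where $1\leq j\leq s$, and represent its entries by integers in $\{0,\ldots,\ell-1\}$.
The polynomial $f(y):=\prod_x(x-y)^{w[x]}$ has $j$ distinct roots, and it is not a constant multiple of an $\ell$th power.
For such a polynomial, Weil's bound (Theorem~5.41 in~\cite{LidlNiederreiter}) states that $|\sum_y\chi(f(y))|\leq(j-1)\sqrt{p}$, where $\chi(0):=0$.
Away from the roots of $f$, we have $\omega^{(wP)[y]}=\chi(f(y))$.
Hence $|\sum_y\omega^{(wP)[y]}|\leq(j-1)\sqrt{p}+j\leq s\sqrt{p}$.
\end{proof}

\begin{thm}
\label{thm.paley}
For every sufficiently large prime $p\equiv1\bmod\ell$, the following hold.
\begin{itemize}
\item[(i)] If $1\leq r\leq p^{1/3}$, then
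\begin{equation*}
\Rig_P^\F(r)\geq cp^2\min\Big\{1,\frac{\log^2p}{r}\Big\}.
\end{equation*}
\item[(ii)] If $1\leq r\leq\log^2p$, then
\begin{equation*}
\Rig_P^\F(r)\geq\Big(1-\frac{1}{\ell}\Big)\bigg(1-\exp\Big(-\frac{c\log^2p}{r+\log p}\Big)\bigg)p^2.
\end{equation*}
\item[(iii)] If $\log^2p\leq r\leq p^{1/3}$, then every systematic data structure for $P$ with redundancy $r$ has query time at least $\frac{c}{r}p\log^2p$.
\end{itemize}
\end{thm}

\begin{proof}
For $r\leq p^{1/3}$ and large $p$, Lemma~\ref{lem.weil} shows that $P$ is $(Cdr,p^{-1/8})$-balanced, and we also have $p/(dr)\geq p^{1/2}\geq C^2$.
Thus, (i) follows from Lemma~\ref{lem.descent} and Corollary~\ref{cor.rigid}, while (iii) follows from Theorem~\ref{thm.data structure}.

For (ii), we apply Theorem~\ref{thm.flat to rigid} at rank $dr$ with
\begin{equation*}
s:=\Big\lceil8\log q\cdot\frac{r+\log p}{\log p}\Big\rceil.
\end{equation*}
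Since $s=\mathrm{O}(\log p)$, we have $8s/p\leq p^{-1/2}$ for large $p$, and so
\begin{equation*}
\gamma\leq\frac{2s}{\sqrt{p}}+q^rp^{-s/4}
\leq\frac{2s}{\sqrt{p}}+q^{-2\log p}
\leq p^{-1/4}.
\end{equation*}
It follows that
\begin{equation*}
\gamma^{1/(2s)}\leq\exp\Big(-\frac{\log p}{8s}\Big)
\leq\exp\Big(-\frac{\log^2p}{128(r+\log p)\log q}\Big),
\end{equation*}
and Lemma~\ref{lem.descent} gives the result.
\end{proof}

Only $(1-\frac{1}{\ell})p(p-1)$ entries of $P$ are nonzero, and so (ii) implies
\begin{equation*}
\Rig_P^\F(r)=\Big(1-\frac{1}{\ell}-o(1)\Big)p^2
\qquad\mbox{whenever }r=o(\log^2p).
\end{equation*}
In this range, no matrix of rank $r$ approximates $P$ substantially better than the zero matrix does.

\subsection{Circuits of depth two}

A \emph{depth-two circuit with arbitrary gates} has a layer of inputs, a layer of middle gates and a layer of outputs.
Each middle gate and each output computes an arbitrary $\F_\ell$-valued function of the values wired into it from earlier layers.
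We measure the circuit by its number of wires.

For explicit linear maps on $\F_2^N$, the best lower bound we know of is $\Omega(N(\log N/\log\log N)^2)$, due to G\'{a}l et al.~\cite{GHKPV}, even if the gates are required to be linear.
Over large fields, connectivity arguments give $\Omega(N\log^2N/\log\log N)$, which is the optimal size of a depth-two superconcentrator~\cite{RT}.
The Paley matrix beats both bounds:

\begin{thm}
\label{thm.circuit}
For every sufficiently large prime $p\equiv1\bmod\ell$, every depth-two circuit with arbitrary gates that computes $w\mapsto wP$ has at least $cp\log^2p$ wires.
\end{thm}

To prove this, we follow Pudl\'{a}k~\cite{Pudlak} in adding up the contributions from many values of $r$.
This uses a standard inequality, whose proof is included in the Appendix.

\begin{lem}
\label{lem.sequence}
Every finitely supported sequence $z_1\geq z_2\geq\cdots\geq0$ satisfies
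\begin{equation*}
\sum_{r\geq1}\bigg(\frac{1}{r}\sum_{i>r}z_i^2\bigg)^{1/2}\leq2\sum_{i\geq1}z_i.
\end{equation*}
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm.circuit}]
Insert a middle gate on every wire that runs directly from an input to an output.
This at most doubles the number of wires.
Let $a_i$ and $b_i$ be the numbers of wires entering and leaving the $i$th middle gate.
Order the gates so that $z_i:=(a_ib_i)^{1/2}$ is nonincreasing, and extend this sequence by zeros.

For each $r$, the circuit gives a systematic data structure with redundancy $r$.
Its advice consists of the values of the first $r$ middle gates, padded with zeros if necessary.
To compute an output, we read all inputs of the remaining middle gates that are wired to that output.
The total number of entries read, over all $p$ outputs, is at most $\sum_{i>r}a_ib_i$.
Writing $c_0$ for the constant in Theorem~\ref{thm.paley}(iii), we get
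\begin{equation*}
\sum_{i>r}z_i^2\geq\frac{c_0p^2\log^2p}{r}
\qquad\mbox{for }\log^2p\leq r\leq p^{1/3}.
\end{equation*}
By Lemma~\ref{lem.sequence}, the number of wires is therefore
\begin{equation*}
\sum_i(a_i+b_i)
\geq2\sum_iz_i
\geq c_0^{1/2}p\log p\sum_{\log^2p\leq r\leq p^{1/3}}\frac{1}{r}
\geq\frac{c_0^{1/2}}{4}p\log^2p
\end{equation*}
once $p$ is large.
\end{proof}

\subsection{The limits of balance}

Can balance alone produce a third logarithm?
The answer is no, already over $\F_2$.
To see this, we adapt a construction of Goldreich, recorded by Dvir~\cite{Dvir}, of good codes whose generator matrices are not very rigid.

\begin{thm}
\label{thm.sharp}
Suppose $1\leq r<k$, $0<\beta<1$ and $n\geq8(k+3)/\beta^2$.
Then some $\beta$-balanced $k\times n$ matrix $G$ over $\F_2$ satisfies
\begin{equation*}
\Rig_G^{\F_2}(r)\leq\frac{9kn}{r}\log\frac{ek}{r}\log\frac{2}{\beta}.
\end{equation*}
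\end{thm}

\begin{proof}
Let $m$ be the least integer with $\sum_{i\leq m}\binom{k}{i}>2^r$, so that $1\leq m\leq k$.
Writing $\xi:=m/r$, the bound $\sum_{i\leq m}\binom{k}{i}\leq(ek/m)^m$ gives
\begin{equation*}
\log2<\xi\log\frac{ek}{r}+\xi\log\frac{1}{\xi}\leq\xi\log\frac{ek}{r}+\xi^{1/2}.
\end{equation*}
One of the last two terms exceeds $\frac13$, and either way, $m\geq r/(9\log\frac{ek}{r})$.

There are fewer than $2^r$ nonzero $(m-1)$-sparse vectors $w$.
By a union bound, some $k\times r$ matrix $X$ has $wX\neq0$ for all of them.
Put $G:=XY+E$, where $Y$ is a uniformly random $r\times n$ matrix, and the entries of $E$ are independent of each other and of $Y$, each equal to $1$ with probability $\delta$.
We choose $\delta<\frac12$ so that $(1-2\delta)^m=\beta/2$, which implies $2\delta\leq\frac{1}{m}\log\frac{2}{\beta}$.

For nonzero $w$, the signs $(-1)^{(wG)[y]}$ are independent over $y$.
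They have mean zero if $wX\neq0$.
Otherwise, $w$ has at least $m$ nonzero entries, and the mean lies in $[0,\beta/2]$.
By Hoeffding's inequality and a union bound, $G$ fails to be $\beta$-balanced with probability at most $2^{k+1}e^{-n\beta^2/8}<\frac14$.
By Markov's inequality, $E$ has at most $2\delta kn$ nonzero entries with probability at least $\frac12$.
Hence some outcome has both properties.
\end{proof}

Corollary~\ref{cor.rigid} is therefore sharp up to a constant factor, and further progress will require some property other than balance.
The Paley matrix has a great deal of additional structure.
Being circulant, it cannot be rigid enough for Valiant's application, by a theorem of Dvir and Liu~\cite{DvirLiu}.
However, their result concerns ranks $p^{1-o(1)}$, and it leaves room for the following, which would suffice for Razborov's:

\begin{conj}
There is a universal constant $\varepsilon>0$ such that the Paley matrix over $\F_2$ satisfies $\Rig_P^{\F_2}(p^\varepsilon)\geq\varepsilon p^2$ for every sufficiently large prime $p$.
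\end{conj}

\section{Appendix}

Here we prove the two elementary estimates that were deferred above.

\begin{proof}[Proof of Lemma~\ref{lem.noise}]
We may assume that $z$ is $j$-sparse, since otherwise the probability is zero.
Call an index $i$ \emph{old} if $x_i$ lies in the support of $z$ or equals one of $x_1,\ldots,x_{i-1}$, and call it \emph{new} otherwise.
Conditioned on $x_1,\ldots,x_{i-1}$, the index $i$ is old with probability at most $2j/h\leq1$.

Suppose $\mathbf{e}_{x_1}+\cdots+\mathbf{e}_{x_j}=z$.
If $i$ is new, then $z[x_i]=0$, and so the location $x_i$ must occur again at a later index, which is necessarily old.
Distinct new indices have distinct locations, and so at least $j/2$ indices are old.
A union bound over the sets of $\lceil j/2\rceil$ indices shows that this has probability at most $2^j(2j/h)^{j/2}=(8j/h)^{j/2}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem.sequence}]
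Write the sequence as a nonnegative combination of flat sequences, in which the indicator of $\{1,\ldots,m\}$ has coefficient $z_m-z_{m+1}$.
The triangle inequality gives
\begin{equation*}
\bigg(\sum_{i>r}z_i^2\bigg)^{1/2}\leq\sum_{m>r}(z_m-z_{m+1})m^{1/2}.
\end{equation*}
Now multiply by $r^{-1/2}$ and sum over $r$.
Since $\sum_{r<m}r^{-1/2}\leq2m^{1/2}$, the total is at most $2\sum_mm(z_m-z_{m+1})=2\sum_iz_i$.
\end{proof}

\end{document}
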